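\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathbf 1}
\newcommand{\ee}{\mathrm e}
\newcommand{\nt}[1]{\left\|#1\right\|_{\T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Positive Lyapunov exponents for the skew-shift Schr\"odinger cocycle at weak coupling}
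\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Lyapunov exponent $L$ of the discrete Schr\"odinger operator with potential $2\lam\cos(2\pi(\binom j2\om+jy+x))$, at an arbitrary fixed energy in $(-2,2)$. We prove that for every small $\lam$ one has $L\ge\gamma\lam^2$, with $\gamma>0$, on a set of frequencies $\om$ whose measure is bounded below independently of $\lam$. For almost every $\om$, the same bound holds on a set of couplings of positive upper logarithmic density at $0$. Han, Lemm and Schlag had obtained analogs of these statements at zero energy, to second order in perturbation theory, for an upper bound on $L$. We also prove that $\liminf_{\lam\to0}L/\lam^2=0$ for almost every $\om$, so the expected Figotin--Pastur asymptotics are false. The proofs rest on a renormalization, uniform in $q$, which turns weak coupling near a rational frequency $p/q$ into strong coupling.
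\end{abstract}

\section{Introduction and main results}

How disordered must a one-dimensional potential be in order to make solutions of the Schr\"odinger equation grow exponentially? For an i.i.d.\ potential, any coupling $\lam>0$ suffices, and inside the free spectrum the growth rate is asymptotic to a multiple of $\lam^2$ \cite{FP}. For the Almost-Mathieu potential with $\lam<1$, the growth rate vanishes on the spectrum. Replacing the linear phase of the latter by a quadratic one is believed to restore the behavior of the random model.

We now describe this model. Let $T(x,y)=(x+y,y+\om)$ be the skew-shift on $\T^2$, and set
\[
\phi_j=\binom j2\om+jy+x,\qquad v_j=2\cos(2\pi\phi_j),
\]
so that $T^j(x,y)=(\phi_j,y+j\om)$. The equation $\psi_{j+1}+\psi_{j-1}+\lam v_j\psi_j=E\psi_j$ has the transfer matrices
\[
A_j=\begin{pmatrix}E-\lam v_j&-1\\1&0\end{pmatrix},\qquad M_n=A_{n-1}\cdots A_0,
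\]
and the Lyapunov exponent
\begin{equation}\label{eq:L}
L_\om(\lam,E)=\lim_{n\to\infty}\frac1n\int_{\T^2}\log\|M_n(x,y)\|\,dx\,dy\ \ge 0.
\end{equation}
(The exponent in \cite{HLS2} is normalized to be twice this one.)

\begin{conj}[see \cite{B3,HLS2}]\label{conj}
If $\om$ is irrational, then $L_\om(\lam,E)>0$ for all $\lam>0$ and $E\in\R$.
\end{conj}

Herman's bound $L_\om\ge\log\lam$ \cite{Her} settles the case $\lam>1$, and localization at large coupling was proved in \cite{BGS}. At small coupling, Bourgain \cite{B1,B2} obtained positivity on a large set of energies for Diophantine frequencies that are small in terms of $\lam$. His results do not apply to a prescribed energy or to a typical frequency. A finite-size criterion for the golden mean was given in \cite{HLS1}, and two of its three conditions were checked numerically in \cite{KL}. More is known for other models. Kr\"uger treated skew-shifts of high dimension \cite{K1}, and a special sampling function near zero energy \cite{K2}. Shi and Wen \cite{SW} recently proved localization at all couplings when the cosine is replaced by the unbounded tangent.

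The starting point of this paper is the work of Han, Lemm and Schlag \cite{HLS2}. They expand
\[
\mathcal P_n(\lam,E)=\int_{\T^2}\Tr[M_n^*M_n]\,dx\,dy
\]
in powers of $\lam$ at $E=0$, and express the coefficient of $\lam^4$ through quadratic Weyl sums. They show that this coefficient is at least of order $n^2$ in two situations: for each large $n$ on a set of frequencies of uniformly positive measure, and for almost every frequency along a subsequence of $n$. This is what one would see if $L_\om(\lam,0)\sim C\lam^2$ with $C>0$, as they expect. Since only two orders of the expansion are controlled, no lower bound on $L_\om$ follows.

\medskip
We prove the corresponding statements for the Lyapunov exponent itself, at every energy $E\in(-2,2)$. The contributions are as follows.
\begin{itemize}
\item For every small $\lam$, we have $L_\om(\lam,E)\ge\gamma\lam^2$ on a set of frequencies of uniformly positive measure (Theorem \ref{thm:1}).
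\item For almost every $\om$, this bound holds at arbitrarily small couplings. However, $L_\om(\lam,E)/\lam^2$ has no limit as $\lam\to0$ (Theorem \ref{thm:2}).
\item Both results come from two-sided bounds on $L_\om(\lam,E)$ under explicit arithmetic conditions on the parameters (Theorem \ref{thm:3}).
\end{itemize}
Conjecture \ref{conj} in full remains open. In particular, our method needs a large partial quotient of $\om$ and says nothing about the golden mean.

The results are stated in Section \ref{sec:results}. Section \ref{sec:weyl} contains the estimates on Weyl sums. We prove Theorem \ref{thm:3} in Section \ref{sec:local}, and Theorems \ref{thm:1} and \ref{thm:2} in Section \ref{sec:metric}.

\section{Main results}\label{sec:results}

We write $e[x]=\exp(2\pi ix)$ and $\nt x=\dist(x,\Z)$. The symbol $|\cdot|$ denotes Lebesgue measure for sets of reals and cardinality for sets of integers.

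\subsection{Positivity at weak coupling}

\begin{thm}[First main result]\label{thm:1}
Let $E\in(-2,2)$. There are $\gamma,d>0$, depending only on $E$, such that for every interval $J\subset[0,1]$,
\[
\liminf_{\lam\to0}\big|\{\om\in J:\ L_\om(\lam,E)\ge\gamma\lam^2\}\big|\ge d\,|J|.
\]
For $E=0$, any $\gamma<1/(2\ee)$ can be used, with $d$ depending on $\gamma$.
\end{thm}

The upper logarithmic density at $0$ of a set $\mathcal A\subset(0,1]$ is
\[
\limsup_{r\to0}\frac1{\log(1/r)}\int_{\mathcal A\cap[r,1]}\frac{d\lam}\lam.
\]

\begin{thm}[Second main result]\label{thm:2}
Let $E,\gamma,d$ be as in Theorem \ref{thm:1}. For almost every $\om$, the set $\{\lam\le1: L_\om(\lam,E)\ge\gamma\lam^2\}$ has upper logarithmic density at least $d$ at $0$, and
\[
0=\liminf_{\lam\to0}\frac{L_\om(\lam,E)}{\lam^2}<\gamma\le\limsup_{\lam\to0}\frac{L_\om(\lam,E)}{\lam^2}.
\]
\end{thm}

\begin{rmk}
\begin{enumerate}[label=(\roman*)]
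\item For irrational $\om$, the energy $E=0$ lies in the spectrum, so positivity there is not caused by a gap. Indeed, replacing $x$ by $x+\frac12$ changes the sign of the potential, and hence the integrated density of states equals $\frac12$ at $0$. Its values in gaps belong to $\Z+\om\Z$ \cite{DF,DEF}. For $E\ne0$ we do not decide whether $E$ is in the spectrum.
\item Theorem \ref{thm:1} gives $\int_0^1L_\om(\lam,E)\,d\om\gtrsim\lam^2$ for all small $\lam$. Positivity of this average at $E=0$ is the goal of the reformulation by Diophantine equations in \cite{HLS2}.
\end{enumerate}
\end{rmk}

As a weaker form of Conjecture \ref{conj}, it is conjectured in \cite{HLS2} that $\mathcal P_n\ge\exp(n(c_\lam+o(1)))$ with $c_\lam>0$. It is further predicted there that $c_\lam=C\lam^2+o(\lam^2)$ with $C>0$.

\begin{cor}
For irrational $\om$, we have $\frac1n\log\mathcal P_n(\lam,E)\to2L_\om(\lam,E)$. Hence the conjectured bound on $\mathcal P_n$ holds with $c_\lam=2\gamma\lam^2$ for the parameters in Theorem \ref{thm:1}. For each $E\in(-2,2)$, the predicted asymptotics of $c_\lam$ fail for almost every $\om$.
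\end{cor}

\begin{proof}
Jensen's inequality gives $\liminf\frac1n\log\mathcal P_n\ge2L_\om$. Since $T$ is uniquely ergodic, Furman's theorem \cite{Fur} gives $\limsup\frac1n\log\sup_{\T^2}\|M_n\|\le L_\om$. This proves the limit. In particular $c_\lam\le2L_\om$, and Theorem \ref{thm:2} applies.
\end{proof}

\subsection{The exponent near a rational frequency}

We approximate the frequency by $p/q$ and the energy by $2\cos(\pi l/q)$.

\begin{defn}
Let $0<c<1$. A triple of integers $(p,q,l)$ with $\gcd(p,q)=1$ and $0<l<q$ is \emph{$c$-regular} if $\sin(\pi l/q)\ge c$ and
\begin{equation}\label{eq:reg}
1+q\nt{\frac{jp+ml}q}\ge c\left(\frac q{|j|}\right)^{5/6}\qquad\text{for all }j\in\Z\setminus\{0\},\ m\in\{0,\pm1\}.
\end{equation}
For such a triple, define $0<h<q$ by $hp\equiv l\pmod q$, and let $s=\sin(\pi h/q)$.
\end{defn}

Taking $m=1$ and $j\equiv-h$ in \eqref{eq:reg} shows that $\nt{h/q}\ge c^{6/5}$. Hence $s\ge2c^{6/5}$.

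\begin{thm}[Third main result]\label{thm:3}
For all $c\in(0,1)$ and $K,\eps>0$ there is $t_0>0$ with the following property. Let $(p,q,l)$ be $c$-regular, let $\om\neq p/q$, $E=2\cos\pi\rho$ and $\lam>0$, and put
\[
\Lambda=\frac1{|q\om-p|},\qquad t=\frac q\Lambda,\qquad \kappa=\frac{\lam\sqrt\Lambda}{\sin(\pi l/q)}.
\]
Suppose that
\begin{equation}\label{eq:hyp}
t\le t_0,\qquad\kappa\le K,\qquad|q\rho-l|\le t^2,\qquad\nt{hl/q}\le t^2.
\end{equation}
Then
\begin{equation}\label{eq:main}
\log(\kappa s)-\eps\ \le\ \Lambda\,L_\om(\lam,E)\ \le\ \log(1+2\kappa)+\eps.
\end{equation}
\end{thm}

\begin{rmk}
\begin{enumerate}[label=(\roman*)]
\item The threshold $t_0$ does not depend on $q$. This is what makes the theorem applicable to almost every frequency. The hypotheses also allow $E$ to vary in an interval.
\item If $4\mid q$ and $l=q/2$, then $h=q/2$, $s=1$ and $\nt{hl/q}=0$. For instance, the triple $(1,4,2)$ shows that for fixed $\kappa>1$,
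\[
L_\om(\lam,0)\ge\frac{\log\kappa-o(1)}{\kappa^2}\,\lam^2\qquad\text{for }\om=\frac14\pm\frac{\lam^2}{4\kappa^2},\quad\lam\to0.
\]
\end{enumerate}
\end{rmk}

\subsection{Discussion of the method}

Write $\om=p/q+\de$. The sequence $e[\phi_j]$ is a sum of $q$ waves of amplitude $q^{-1/2}$, whose frequencies drift at speed $\de$. The lattice splits into blocks of length about $\Lambda$, and on each block exactly one wave passes through resonance. The last two conditions in \eqref{eq:hyp} make the matrix coefficient of this wave nearly nilpotent. We show that the transfer matrix across the $r$th block is then close to
\[
\Id+2\kappa\cos(2\pi(x+\theta_r))\,N^{(r)},
\]
where the nilpotent matrix $N^{(r)}$ is rotated by the angle $\pm\pi h/q$ from one block to the next. In a rotating frame, these are Schr\"odinger matrices with a cosine potential at coupling $\kappa s$. The lower bound in \eqref{eq:main} is Herman's bound for the new model.

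Several ingredients come from earlier work. The use of a slowly drifting frequency near $\om=0$ is due to Bourgain \cite{B1,B2}. At first order in $\lam$, the block decomposition is the classical asymptotic formula for Weyl sums \cite{HL,FJK}, which also underlies the almost-sure bound in \cite{HLS2}. Controlling a product through its first two iterated sums is the basic idea of rough path theory \cite{Lyo,Dav}. Cellarosi and Selk \cite{CS} constructed a rough path above the scaling limit of Weyl sums with random frequency; we need bounds for a fixed frequency and all phases. The combination of Parseval's identity with Weyl bounds in Lemma \ref{lm:second} has a counterpart in \cite{SW}. Finally, we make Herman's bound stable under errors by using hyperbolicity at complex phases and convexity, following Sorets and Spencer \cite{SS} and Avila \cite{Avi}.

\section{Weyl sums with matrix coefficients}\label{sec:weyl}

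\subsection{Setup}

In this section and the next, we assume the hypotheses of Theorem \ref{thm:3}. We fix $Y\ge1$, and let $y\in\R$ and $x\in\C$ with $|\im x|\le2Y$. Implicit constants depend only on $c,K,Y$, and $t$ is small in terms of these. Put
\[
\de=\om-p/q,\qquad\al=l/q,\qquad g=\lam/\sin\pi\al,\qquad\mathcal L=\log(1/t).
\]
Then $q|\de|=1/\Lambda$, $q^2|\de|=t$, $g\sqrt\Lambda=\kappa\lesssim1$ and $g\sqrt q\lesssim\sqrt t$.

Let $R_\beta$ be the rotation of the plane by the angle $\pi\beta$. There are fixed linear maps $\Pi_0,\Pi_{\pm1}$ on $2\times2$ matrices such that
\begin{equation}\label{eq:Pi}
R_\beta^{-1}AR_\beta=\sum_{|m|\le1}e[m\beta]\,\Pi_mA.
\end{equation}
Define
\[
N=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad N(\beta)=R_\beta^{-1}NR_\beta,\qquad N_j=N(j\al).
\]
We have $N(\beta)=u(\beta)w(\beta)^T$, where $w(\beta),u(\beta)$ are the images of the standard basis under $R_\beta^{-1}$. Consequently,
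\begin{equation}\label{eq:angle}
\|N(\beta')N(\beta)\|=|w(\beta')\cdot u(\beta)|=|\sin\pi(\beta'-\beta)|.
\end{equation}
With $P=\left(\begin{smallmatrix}\sin\pi\al&0\\-\cos\pi\al&1\end{smallmatrix}\right)$, a direct computation gives
\[
PA_jP^{-1}=R_\al\big(\Id+(gv_j+\zeta)N\big),\qquad\zeta=\frac{2\cos\pi\al-E}{\sin\pi\al}=O(t^2/q).
\]
For an interval of integers $I$, define the following products, with larger indices to the left:
\[
\widetilde U(I)=\prod_{j\in I}\big(\Id+(gv_j+\zeta)N_j\big),\qquad U(I)=\prod_{j\in I}(\Id+gv_jN_j).
\]
Then
\begin{equation}\label{eq:frame}
PM_nP^{-1}=R_{n\al}\,\widetilde U([0,n)).
\end{equation}
The coefficients of $g$ and $g^2$ in $U(I)$ are
\[
S(I)=\sum_{j\in I}v_jN_j,\qquad S_2(I)=\sum_{i,j\in I,\ i<j}v_jv_iN_jN_i.
\]

\subsection{The first-order sum}

We use the following bound of Fiedler, Jurkat and K\"orner. If $\gcd(a,r)=1$ and $|\vartheta-a/r|\le r^{-2}$, then for every interval $I$ and every $\xi\in\R$,
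\begin{equation}\label{eq:FJK}
\Big|\sum_{j\in I}e[\vartheta j^2/2+\xi j]\Big|\lesssim\frac{|I|}{\sqrt r}+\sqrt r,
\end{equation}
with an absolute constant. (Apply \cite[Theorem 5]{FJK}, which is also quoted in \cite{HLS2}, to pieces of $I$ of length about $r/4$.) Define the nondecreasing functions
\[
W(n)=\begin{cases}\sqrt q\,(n/q)^{2/5},&n\le q,\\ \min\{n/\sqrt q,\sqrt\Lambda\},&n>q,\end{cases}
\qquad W_0(n)=\min\{W(n),\sqrt q\}.
\]

\begin{lm}\label{lm:weyl}
For $\vartheta\in\{\pm\om,\pm2\om\}$ and $|I|\le2\Lambda$, the sum in \eqref{eq:FJK} is $O(W(|I|))$. In particular, $\|S(I)\|\lesssim W(|I|)$.
\end{lm}

\begin{proof}
By conjugation we may assume $\vartheta=k\om$ with $k\in\{1,2\}$. Let $n=|I|$.

If $n\le q$, Dirichlet's theorem gives a reduced fraction $a/r$ with $r\le n$ and $|r\vartheta-a|\le1/n$. Then $q\nt{krp/q}\le q/n+2t\le2q/n$. So \eqref{eq:reg} with $j=kr$ and $m=0$ yields $r\gtrsim q(n/q)^{6/5}$, and \eqref{eq:FJK} gives the claim.

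If $n>q$, applying \eqref{eq:FJK} with the fraction $kp/q$ gives the bound $n/\sqrt q$. Next, choose a reduced fraction $a/r$ with $r\le8\Lambda$ and $|r\vartheta-a|\le1/(8\Lambda)$. Suppose that $r<\Lambda/8$, so that $kr|\de|\le1/(4q)$. If $q\nmid kr$, then $\nt{r\vartheta}\ge3/(4q)$. If $q\mid kr$, then $\nt{r\vartheta}=kr|\de|\ge1/\Lambda$. Both are impossible. Thus $r\ge\Lambda/8$, and \eqref{eq:FJK} gives the bound $\sqrt\Lambda$.

The last claim follows from \eqref{eq:Pi}.
\end{proof}

To isolate the resonant wave, we write $e[\phi_j]=e[x]\,\chi_j\,e[\varphi_j]$, where
\[
\chi_j=e\Big[\frac pq\binom j2\Big],\qquad\varphi_j=\binom j2\de+jy.
\]
Note that $\chi_{j+k}=\chi_j\chi_k\,e[pjk/q]$. The set $\Xi=\{\xi\in\R:\chi_q\,e[q\xi]=1\}$ is a coset of $q^{-1}\Z$. For $\xi\in\Xi$, the sequences $\chi_je[j\xi]$ and $N_j$ are $q$-periodic. We define
\[
G(\xi)=\frac1q\sum_{j\bmod q}\chi_je[j\xi],\qquad\mathcal G(\xi)=\frac1q\sum_{j\bmod q}\chi_je[j\xi]N_j,\qquad e[\beta(\xi)]=\overline{\chi_h}\,e[-h\xi].
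\]
Shifting $j$ by $k$ gives $G(\xi)=\chi_ke[k\xi]\,G(\xi+kp/q)$. Hence $|G|$ is constant, and it equals $q^{-1/2}$ by Parseval's identity. Taking $k=\pm h$ and using $\chi_h\chi_{-h}=e[h\al]$, we get
\[
G(\xi+\al)=G(\xi)\,e[\beta(\xi)],\qquad G(\xi-\al)=G(\xi)\,e[-\beta(\xi)]\,e[-h\al].
\]
By \eqref{eq:Pi}, $\mathcal G(\xi)=\sum_mG(\xi+m\al)\Pi_mN$. Since $\nt{h\al}\le t^2$, we conclude that
\begin{equation}\label{eq:gauss}
\mathcal G(\xi)=G(\xi)\big(N(\beta(\xi))+O(t^2)\big),\qquad\beta(\xi+1/q)=\beta(\xi)-h/q\pmod1.
\end{equation}

For fixed $y$, the \emph{blocks}
\[
B_\xi=\Big\{j\in\Z:\ -\frac1{2q}\le y+j\de-\xi<\frac1{2q}\Big\},\qquad\xi\in\Xi,
\]
partition $\Z$ into intervals of length $\Lambda+O(1)$. The center of $B_\xi$ is within $O(1)$ of $j_\xi=\frac12+(\xi-y)/\de$.

\begin{lm}\label{lm:first}
Let $\xi\in\Xi$, and let $I$ be an interval on which $|y+j\de-\xi|\le3/(4q)$. Put $\sigma(I)=G(\xi)\sum_{j\in I}e[\varphi_j-j\xi]$. Then
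\begin{equation}\label{eq:first}
S(I)=\big(e[x]\sigma(I)+e[-x]\overline{\sigma(I)}\big)N(\beta(\xi))+O(\sqrt q).
\end{equation}
Moreover,
\begin{equation}\label{eq:sigma}
|\sigma(I)|\lesssim\min\Big\{\sqrt\Lambda,\ \frac{\sqrt q\,\Lambda}{\dist(I,j_\xi)}\Big\},\qquad|\sigma(B_\xi)|=\sqrt\Lambda+O(\sqrt q).
\end{equation}
\end{lm}

\begin{proof}
Up to a constant, $\varphi_j-j\xi=\frac\de2(j-j_\xi)^2$. The derivative of this phase is monotone and at most $\frac12$ in modulus on $I$. By van der Corput's lemma \cite[Lemma 4.8]{Tit}, the sum defining $\sigma(I)$ differs by $O(1)$ from the corresponding integral. Now \eqref{eq:sigma} follows from
\[
\Big|\int_{\R}e[\de u^2/2]\,du\Big|=|\de|^{-1/2},\qquad\Big|\int_a^\infty e[\de u^2/2]\,du\Big|\lesssim\min\Big\{|\de|^{-1/2},\frac1{|\de|a}\Big\}\quad(a>0).
\]

By Fourier inversion, $\chi_jN_j=\mathcal G(\xi)e[-j\xi]+d_j$, where $d_j=\sum'\mathcal G(\xi')e[-j\xi']$ and $\sum'$ runs over $\xi'\in\Xi/\Z$ with $\xi'\neq\xi$. In view of \eqref{eq:gauss} and $t^2\sqrt\Lambda\le\sqrt q$, it remains to show that $\sum_{j\in I}d_je[\varphi_j]=O(\sqrt q)$. The terms containing $e[-x]$ are then handled by conjugation, since $N_j$ is real.

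For $|u-\xi|\le3/(4q)$, set
\[
D_j(u)={\sum}'\ \frac{\mathcal G(\xi')e[-j\xi']}{e[u-\xi']-1},\qquad\text{so that}\qquad d_j=e[u]D_{j+1}(u)-D_j(u).
\]
Termwise differentiation gives $\|D_j'(u)\|\lesssim q^{-1/2}\sum_{k\ge1}(q/k)^2\lesssim q^{3/2}$. At the point $u=\xi+1/(2q)$, telescoping gives
\[
\sum_{i=0}^{q-1}d_{j+i}\,e[iu]=\big(e[q(u-\xi)]-1\big)D_j(u)=-2D_j(u).
\]
The left side is $O(\sqrt q)$, by \eqref{eq:FJK} with $\vartheta=p/q$ and $\|\mathcal G(\xi)\|\lesssim q^{-1/2}$. Together with the derivative bound, this shows that $D_j(u)=O(\sqrt q)$ for all $u$ in our range. Finally, with $u_j=y+j\de=\varphi_{j+1}-\varphi_j$,
\[
d_je[\varphi_j]=e[\varphi_{j+1}]D_{j+1}(u_j)-e[\varphi_j]D_j(u_j).
\]
Summing over $I$ leaves two boundary terms and an error $O(|I||\de|q^{3/2})$. All three are $O(\sqrt q)$.
\end{proof}

\subsection{The second-order sum}

The next lemma is the main estimate. It is essential that no factor $\log q$ appears.

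\begin{lm}\label{lm:second}
If $|I|=n\le\Lambda/4$, then
\[
\|S_2(I)\|\lesssim W_2(n):=\begin{cases}q\,(n/q)^{11/15},&n\le q,\\ \min\{n,\sqrt{q\Lambda}\}\,\mathcal L,&n>q.\end{cases}
\]
\end{lm}

\begin{proof}
Throughout, $H$ runs over $1,2,4,\dots$. We note that
\begin{equation}\label{eq:sums}
\sum_{H\le n}\Big(W_0(H)W(n)+q\min\{1,H/q\}^{11/15}\Big)\lesssim W_2(n).
\end{equation}

\emph{Step 1: Products of first-order sums.} Let $I',I''$ be adjacent intervals of total length at most $\Lambda/4$. For any $y$, there is one $\xi$ for which Lemma \ref{lm:first} applies to both. Since $N(\beta(\xi))^2=0$, we obtain
\begin{equation}\label{eq:prod}
\|S(I'')S(I')\|\lesssim\sqrt q\,\big(\|S(I')\|+\|S(I'')\|+\sqrt q\big).
\end{equation}
If both lengths are at most $H$, it follows that
\begin{equation}\label{eq:prod2}
\|S(I'')S(I')\|\lesssim W_0(H)W(H).
\end{equation}
Here we used Lemma \ref{lm:weyl} alone for $H\le q$, and combined it with \eqref{eq:prod} for $H>q$.

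\emph{Step 2: Decomposition into scales.} Given $i<j$ with $j-i=k$, there are $\min\{k,2H-k\}_+$ integers $\nu$ with $\nu-H\le i<\nu\le j<\nu+H$. Since $\sum_H(2H)^{-1}\min\{k,2H-k\}_+=1$, we have
\[
S_2(I)=\sum_H\frac1{2H}\sum_{\nu\in I}S\big(I\cap[\nu,\nu+H)\big)\,S\big(I\cap[\nu-H,\nu)\big).
\]
Let $I_H$ be the interval of those $\nu$ for which $[\nu-H,\nu+H)\subset I$. At most $\min\{2H,n\}$ points of $I$ lie outside $I_H$. By \eqref{eq:prod2}, they contribute $O(W_0(H)W(n))$ if $H\le n$, and $O(\frac nHW_0(n)W(n))$ if $H>n$. The total is $O(W_2(n))$.

It remains to treat $\nu\in I_H$, so we assume $2H\le n$. Consider the trigonometric polynomial
\[
F(x,y)=S([0,H))\,S([-H,0))=\sum_{a\in\{0,\pm2\}}\ \sum_{|k|<2H}\widehat F(a,k)\,e[ax+ky].
\]
The $v_j$ are orthogonal on $\T^2$, so each of the two factors has $L^2(\T^2)$ norm $O(\sqrt H)$. We use Lemma \ref{lm:weyl} for $H\le q$ and \eqref{eq:prod} for $H>q$. Parseval's identity then gives
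\begin{equation}\label{eq:pars}
\Big(\sum_{a,k}\|\widehat F(a,k)\|^2\Big)^{1/2}\lesssim W_0(H)\sqrt H.
\end{equation}
The term with index $\nu\in I_H$ equals $R_{\nu\al}^{-1}F(T^\nu(x,y))R_{\nu\al}$. By \eqref{eq:Pi}, the contribution of $I_H$ is therefore at most a constant times
\begin{equation}\label{eq:bulk}
\frac1H\sum_{a,k}\sum_{|m|\le1}\|\widehat F(a,k)\|\,\Big|\sum_{\nu\in I_H}e\big[a\phi_\nu+\nu(k\om+m\al)\big]\Big|.
\end{equation}

\emph{Step 3: The terms with $a=\pm2$.} The inner sum is $O(W(n))$ by Lemma \ref{lm:weyl}. By Cauchy--Schwarz and \eqref{eq:pars}, these terms contribute $O(W_0(H)W(n))$.

\emph{Step 4: The terms with $a=0$.} The coefficient $\widehat F(0,k)$ is a sum of at most $H$ products $N_jN_i$ with $j-i=|k|$, with unimodular coefficients. By \eqref{eq:angle},
\begin{equation}\label{eq:sin}
\|\widehat F(0,k)\|\le H|\sin\pi k\al|.
\end{equation}
In particular, we may assume $k\ne0$. Call $(k,m)$ resonant if $q\mid kp+ml$.

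For a resonant pair, $k\equiv-mh\pmod q$, and so $\nt{k\al}\le t^2$. By \eqref{eq:reg}, such pairs occur only if $H\gtrsim q$, and there are $O(H/q)$ of them. By \eqref{eq:sin}, their contribution to \eqref{eq:bulk} is $\lesssim Ht^2n/q\le t^2\Lambda^2/q=q$.

For a nonresonant pair, $|k\de|\le1/(4q)$ implies that $\nt{k\om+m\al}\ge\frac34\nt{(kp+ml)/q}$. The inner sum is geometric, so by \eqref{eq:pars} these pairs contribute
\[
\lesssim\frac{W_0(H)}{\sqrt H}\,\Sigma^{1/2},\qquad\text{where}\quad\Sigma=\sum_{(k,m)\text{ nonresonant}}\nt{\frac{kp+ml}q}^{-2}.
\]
Suppose that $H\le q/4$, and fix $m$. The points $(kp+ml)/q$ in this sum are distinct nonzero elements of $q^{-1}\Z/\Z$. By \eqref{eq:reg}, their distances from $0$ and from each other are $\gtrsim q^{-1}(q/H)^{5/6}$. Hence $\Sigma\lesssim q^2(H/q)^{5/3}$, and the contribution is $\lesssim q(H/q)^{11/15}$. If $H>q/4$, each residue occurs $O(H/q)$ times. Then $\Sigma\lesssim qH$, and the contribution is $\lesssim q$.

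Summing over $H$ with \eqref{eq:sums} proves the lemma.
\end{proof}

\section{Proof of the bounds near a rational frequency (Theorem \ref{thm:3})}\label{sec:local}

\subsection{The transfer matrix across a block}

For an interval $I\subset B_\xi$, let $f_I(x)=g\big(e[x]\sigma(I)+e[-x]\overline{\sigma(I)}\big)$. By \eqref{eq:sigma}, $|f_I|\lesssim1$. The following proposition says that only the first order of the perturbation series survives on a block, although this order is not small.

\begin{prop}\label{prop:block}
For every $\xi\in\Xi$ and every interval $I\subset B_\xi$,
\[
\widetilde U(I)=\Id+f_I(x)N(\beta(\xi))+O(t^{1/4}).
\]
\end{prop}

We first deduce Theorem \ref{thm:3}, and prove the proposition afterwards.

\subsection{Proof of Theorem \ref{thm:3}}

Number the blocks from left to right by $r\in\Z$, and let $U_r$ be the matrix $\widetilde U$ of the $r$th block. By Proposition \ref{prop:block} and \eqref{eq:sigma},
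\begin{equation}\label{eq:Ur}
U_r=\Id+f_r\,u_rw_r^T+O(t^{1/4}),\qquad f_r=2\kappa\cos(2\pi(x+\theta_r)).
\end{equation}
Here $\theta_r$ is real, and $u_r,w_r$ are real unit vectors. By \eqref{eq:angle} and \eqref{eq:gauss}, they satisfy $|w_{r+1}\cdot u_r|=s$.

The interval $[0,n)$ consists of $n/\Lambda+O(1)$ full blocks and at most two partial ones. The matrices of the partial blocks are bounded and have determinant one. By \eqref{eq:frame}, $\log\|M_n\|$ thus differs by $O(1)$ from the logarithm of the norm of a product of $n/\Lambda+O(1)$ consecutive matrices $U_r$.

For real $x$, we have $\|U_r\|\le1+2\kappa+O(t^{1/4})$. This proves the upper bound in \eqref{eq:main}.

For the lower bound we may assume $\kappa s\ge1$, and so $\kappa\ge1$. Let $L(b)$ be the limit \eqref{eq:L} with $x$ replaced by $x+ib$. Since $\log\|M_n\|$ is subharmonic and periodic in $x$, the function $L(b)$ is convex. Hence
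\begin{equation}\label{eq:convex}
L_\om(\lam,E)=L(0)\ge2L(Y)-L(2Y).
\end{equation}
Let $\eta=4\ee^{-2\pi Y}$. We will choose $Y$ large in terms of $c$ and $\eps$, and in particular so that $\eta\le s^2/8$. We then take $t_0$ so small that the error in \eqref{eq:Ur} has norm at most $1$. In the rest of this proof, the implicit constants are absolute.

Let $\im x=b\in\{Y,2Y\}$. Then
\[
\log|f_r|=\log\kappa+2\pi b+O(\eta),\qquad U_r=f_r(u_rw_r^T+\mathcal E_r),\qquad\|\mathcal E_r\|\le\eta.
\]
Consider the cones $\mathcal C_r=\{V\in\C^2:|w_r\cdot V|\ge\frac s2\|V\|\}$. For $V\in\mathcal C_r$, we have
\[
U_rV=f_r\,(w_r\cdot V)(u_r+V'),\qquad\|V'\|\le2\eta/s\le s/4.
\]
It follows that $U_rV\in\mathcal C_{r+1}$, and that
\[
|w_{r+1}\cdot U_rV|=|f_r|\,|w_r\cdot V|\,\big(s+O(\eta/s)\big).
\]
Each cone contains an orthonormal basis, so iterating this identity determines the growth rate of the norm. Therefore
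\[
\Lambda L(b)=\log(\kappa s)+2\pi b+O(\eta/s^2),\qquad b\in\{Y,2Y\}.
\]
The terms $2\pi b$ cancel in \eqref{eq:convex}, and we obtain $\Lambda L(0)\ge\log(\kappa s)-O(\eta/s^2)$. Since $s\ge2c^{6/5}$, the error is at most $\eps$ for $Y$ large in terms of $c$ and $\eps$. This proves Theorem \ref{thm:3}. \qed

\subsection{Proof of Proposition \ref{prop:block}}

Write $N_*=N(\beta(\xi))=uw^T$. We begin with two reductions.

First, it suffices to prove the statement with $U$ in place of $\widetilde U$. Indeed, it then follows that $\|U(I')\|\le C$ for all intervals $I'\subset B_\xi$. Expanding $\widetilde U(I)$ in powers of $\zeta$ gives
\[
\|\widetilde U(I)-U(I)\|\le C\big((1+C|\zeta|)^{|I|}-1\big)\lesssim\Lambda t^2/q=t.
\]
Second, we may assume $|I|\le\Lambda/4$. A general $I$ is a union of at most five such intervals, $f_I$ is additive in $I$, and $N_*^2=0$.

Write $U=\Id+X+X_2+Z$, where $X=gS$ and $X_2=g^2S_2$. Lemmas \ref{lm:first} and \ref{lm:second} give
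\[
X(I)=f_IN_*+O(\sqrt t),\qquad X_2(I)=O(\sqrt t\,\mathcal L).
\]
So we have to show that $Z(I)=O(t^{1/4})$.

We use a norm in which $N_*$ is small. Let $\mu=t^{1/20}$, define $D$ by $Du=\mu u$ and $Dw=w$, and put $\|A\|_*=\|DAD^{-1}\|$. This norm is submultiplicative, and
\[
\|N_*\|_*=\mu,\qquad\mu\|A\|\le\|A\|_*\le\mu^{-1}\|A\|.
\]
For $1\le2^k\le\Lambda$, cut $I$ from left to right into intervals of length $2^k$, the last one possibly shorter. With maxima and sums taken over these $O(\Lambda/2^k)$ intervals, define
\begin{align*}
a_k&=\max\big(\|X\|_*+\|X_2\|_*\big),&b_k&=\max\|X_2\|_*,\\
V_k&=\sum\big(\|X\|_*+\|X_2\|_*\big),&z_k&=\sum\|Z\|_*.
\end{align*}
Note that $z_0=0$. Let $\tau_k=\min\{1,(2^k/q)^{2/15}\}$. We claim that
\begin{equation}\label{eq:claim}
a_k\lesssim\mu\tau_k,\qquad b_kV_k\lesssim t^{3/8}\tau_k.
\end{equation}

Let $n=2^k$. If $n\le q$, Lemmas \ref{lm:weyl} and \ref{lm:second} give
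\[
a_k\lesssim\mu^{-1}g\sqrt q\,(n/q)^{2/5},\qquad b_k\lesssim\mu^{-1}g^2q\,(n/q)^{11/15},\qquad V_k\lesssim(\Lambda/n)\,a_k.
\]
Hence $a_k\lesssim\mu\tau_k$ and $b_kV_k\lesssim\mu^{-2}g^3\sqrt q\,\Lambda\,\tau_k$.

If $n>q$, Lemmas \ref{lm:first} and \ref{lm:second} give
\[
a_k\lesssim\mu+\mu^{-1}\sqrt t\,\mathcal L\lesssim\mu,\qquad b_k\lesssim\mu^{-1}g^2\min\{n,\sqrt{q\Lambda}\}\,\mathcal L.
\]
For each integer $i\ge0$, only $O(1)$ of the intervals have distance from $j_\xi$ in $[in,(i+1)n)$. By \eqref{eq:first} and \eqref{eq:sigma},
\[
\sum\|S\|\lesssim\sqrt\Lambda+\sum_{1\le i\le\Lambda/n}\frac{\sqrt q\,\Lambda}{in}+\frac{\sqrt q\,\Lambda}n\lesssim\sqrt\Lambda+\frac{\sqrt q\,\Lambda}n\,\mathcal L.
\]
Also $\sum\|X_2\|\lesssim(\Lambda/n)\,g^2\sqrt{q\Lambda}\,\mathcal L\lesssim g\sqrt q\,\Lambda\mathcal L/n$. Thus $V_k\lesssim\mu^{-1}g(\sqrt\Lambda+\sqrt q\,\Lambda/n)\mathcal L$, and $b_kV_k\lesssim\mu^{-2}g^3\sqrt q\,\Lambda\,\mathcal L^2$.

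Since $g^3\sqrt q\,\Lambda\lesssim\sqrt t$ and $\mu^{-2}\sqrt t\,\mathcal L^2=t^{2/5}\mathcal L^2$, the claim \eqref{eq:claim} follows in both cases.

Now let an interval of generation $k+1$ consist of a left part $I'$ and a right part $I''$ of generation $k$ (the latter may be empty). We mark the quantities belonging to them with primes. From $U=U''U'$ and $X_2=X_2'+X_2''+X''X'$, we find
\begin{align*}
Z={}&Z'+Z''+(X''+X_2'')Z'+Z''(X'+X_2')+Z''Z'\\
&+X''X_2'+X_2''X'+X_2''X_2'.
\end{align*}
Summing over the intervals gives
\[
z_{k+1}\le(1+a_k+z_k)\,z_k+b_kV_k.
\]
Observe that $\sum_{i\le k}\tau_i\lesssim\tau_k\mathcal L$. Suppose that $z_i\le\mu\tau_i$ for all $i\le k$. Then $\prod_{i\le k}(1+a_i+z_i)\le\exp(O(\mu\mathcal L))\le2$, and hence
\[
z_{k+1}\le2\sum_{i\le k}b_iV_i\lesssim t^{3/8}\mathcal L\,\tau_k.
\]
For small $t$ this is at most $\mu\tau_{k+1}$, so the induction continues. At the first generation that consists of $I$ alone, we obtain $\|Z(I)\|\lesssim\mu^{-1}t^{3/8}\mathcal L\lesssim t^{1/4}$. This proves Proposition \ref{prop:block}. \qed

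\section{Proof of the metric results (Theorems \ref{thm:1} and \ref{thm:2})}\label{sec:metric}

\subsection{Regular fractions}

We need a positive proportion of all fractions to satisfy the hypotheses of Theorem \ref{thm:3}. In the next lemma it matters that $c$ does not depend on $\eta$, because $\eta$ will be chosen in terms of $c$.

\begin{lm}\label{lm:count}
For every $\rho\in(0,1)$ there is $c>0$ with the following property. For each $\eta\in(0,\frac12)$ there is $d_0>0$ such that, for every interval $J\subset[0,1]$ and all sufficiently large $Q$, at least $d_0|J|Q^2$ reduced fractions $p/q\in J$ with $Q\le q\le2Q$ belong to a $c$-regular triple $(p,q,l)$ with
\[
|q\rho-l|\le\eta,\qquad\nt{hl/q}\le\eta.
\]
For $\rho=\frac12$, these triples can be chosen with $s=1$.
\end{lm}

The proof is given at the end of the section.

\subsection{Proof of Theorems \ref{thm:1} and \ref{thm:2}}

Write $E=2\cos\pi\rho$ with $\rho\in(0,1)$, and take $c$ from Lemma \ref{lm:count}. Let $s_0=2c^{6/5}$ if $E\neq0$, and $s_0=1$ if $E=0$. Fix $\kappa_0>0$ and $\eps\in(0,1)$. Let $t_0<\frac14$ be given by Theorem \ref{thm:3} with $K=2\kappa_0$. Set
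\[
\Lambda_1=\frac{\kappa_0^2\sin^2\pi\rho}{\lam^2},\qquad Q=\frac{t_0\Lambda_1}2,\qquad\eta=\frac{t_0^2}{16}.
\]
To each fraction provided by Lemma \ref{lm:count}, we attach the interval of frequencies
\[
\om=\frac pq+\frac1{q\Lambda},\qquad\Lambda_1\le\Lambda\le(1+\eps)\Lambda_1.
\]
On it, $t_0/4\le t\le t_0$, and so $\eta\le t^2$. Since $l/q\to\rho$ as $\lam\to0$, we also have $\ee^{-\eps}\kappa_0\le\kappa\le2\kappa_0$ for small $\lam$. Theorem \ref{thm:3} and $L_\om\ge0$ now give
\begin{equation}\label{eq:window}
\frac{\log(\kappa_0s_0)-2\eps}{(1+\eps)\,\kappa_0^2\sin^2\pi\rho}\ \le\ \frac{L_\om(\lam,E)}{\lam^2}\ \le\ \frac{\log(1+4\kappa_0)+\eps}{\kappa_0^2\sin^2\pi\rho}.
\end{equation}
Each of these intervals has length at least $\eps t_0/(8Q^2)$ and lies within $t_0/Q^2$ of its fraction. The fractions are $1/(4Q^2)$-separated. So the intervals are disjoint, and all but at most one of them lie in $J$. Let $\Omega_\lam$ be the set of $\om\in[0,1]$ satisfying \eqref{eq:window}. We have shown that
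\begin{equation}\label{eq:local}
\liminf_{\lam\to0}|\Omega_\lam\cap J|\ge d\,|J|,\qquad d=\eps t_0d_0/8.
\end{equation}
Take $\kappa_0=\sqrt\ee/s_0$. As $\eps\to0$, the left side of \eqref{eq:window} tends to $s_0^2/(2\ee\sin^2\pi\rho)$. This proves Theorem \ref{thm:1}.

For Theorem \ref{thm:2}, note that $L_\om(\lam,E)$ is upper semicontinuous in $(\om,\lam)$, and hence measurable. Let $\Delta(\om)$ be the upper logarithmic density of $\{\lam\le1:\om\in\Omega_\lam\}$ at $0$. By Fubini's theorem, the reverse Fatou lemma and \eqref{eq:local}, we have $\int_J\Delta\,d\om\ge d|J|$ for every interval $J$. Lebesgue's differentiation theorem gives $\Delta\ge d$ almost everywhere.

With the above choice of $\kappa_0$, this yields the density statement and the bound on the upper limit. We then apply it with $\kappa_0=1,2,3,\dots$ and $\eps=\frac12$. The right side of \eqref{eq:window} tends to $0$ as $\kappa_0\to\infty$, so the lower limit vanishes for almost every $\om$. This proves Theorem \ref{thm:2}. \qed

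\subsection{Proof of Lemma \ref{lm:count}}

Let $l=l(q)$ be an integer nearest to $q\rho$. If $c\le\frac12\sin\pi\rho$, then $0<l<q$ and $\sin(\pi l/q)\ge c$ for large $q$. Let $\bar p$ be the inverse of $p$ modulo $q$, and consider the point
\[
(\vartheta_0,\vartheta_1,\vartheta_2,\vartheta_3)=\Big(\frac pq,\ \frac{\bar p}q,\ \frac{\bar pl}q,\ \frac{\bar pl^2}q\Big)\in\T^4.
\]
Modulo $1$, we have $\vartheta_2=h/q$ and $\vartheta_3=hl/q$.

\emph{Step 1: Reduction to finitely many conditions.} Put $\eps_r=(c/(1+|r|))^{6/5}$. Suppose that \eqref{eq:reg} fails for $(j,m)$, and choose $r\equiv jp+ml\pmod q$ with $|r|\le q/2$. Then $|j|/q<\eps_r\le\frac12$ and $j\equiv\bar p(r-ml)$. Hence
\begin{equation}\label{eq:bad}
0<\nt{r\vartheta_1-m\vartheta_2}<\eps_r.
\end{equation}
For fixed $q,r,m$, the map $n\mapsto n(r-ml)/q$ is a homomorphism from $\Z/q\Z$ to $\T$. In any finite subgroup of $\T$, the proportion of elements with $0<\nt{\cdot}<\eps_r$ is at most $2\eps_r$. So \eqref{eq:bad} holds for at most $2q\eps_r$ residues $p$. The pairs $(r,m)$ with $|r|>R$ therefore exclude $O(Q^2R^{-1/5})$ fractions in total.

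It now suffices to find, for each fixed $R$ and all large $Q$, at least $2d_0|J|Q^2$ fractions that meet the other requirements and avoid \eqref{eq:bad} for $|r|\le R$, with $d_0$ independent of $R$ and $J$. We then choose $R$ large in terms of $d_0|J|$.

\emph{Step 2: The denominators.} If $\rho$ is irrational, let $\mathcal Q$ be the set of $q\in[Q,2Q]$ with $\nt{q\rho}\le\eta$. If $\rho=a/b$ in lowest terms, let $\mathcal Q$ be the set of multiples of $b^2$ in $[Q,2Q]$. In both cases $|\mathcal Q|\gtrsim Q$ for large $Q$, with a constant depending only on $\rho$ and $\eta$. Let $\Phi$ denote Euler's function. By Cauchy--Schwarz and the standard bound $\sum_{Q\le q\le2Q}1/\Phi(q)\lesssim1$, the set $\mathcal F$ of reduced fractions in $[0,1]$ with denominator in $\mathcal Q$ has $\gtrsim Q^2$ elements.

\emph{Step 3: Equidistribution.} We claim that over $\mathcal F$, as $Q\to\infty$, the pair $(\vartheta_0,\vartheta_1)$ is equidistributed in $\T^2$. For irrational $\rho$, we claim that $(\vartheta_0,\dots,\vartheta_3)$ is equidistributed in $\T^4$. By Weyl's criterion, we need $\sum_{q\in\mathcal Q}|\mathcal K_q|=o(Q^2)$, where
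\[
\mathcal K_q=\sum_{\substack{p\bmod q\\\gcd(p,q)=1}}e\Big[\frac{n_0p+f(l)\bar p}q\Big],\qquad f(l)=n_1+n_2l+n_3l^2.
\]
Here $(n_0,\dots,n_3)\in\Z^4$ is fixed and nonzero, and $n_2=n_3=0$ if $\rho$ is rational.

If $n_0\ne0$, Weil's bound for Kloosterman sums \cite[Corollary 11.12]{IK} gives $\mathcal K_q=O(q^{2/3})$. If $n_0=0$, then $\mathcal K_q$ is a Ramanujan sum, and
\[
|\mathcal K_q|\le\frac{\Phi(q)}{\Phi\big(q/\gcd(q,f(l))\big)}.
\]
For constant $f$, this is at most $|n_1|$. In the remaining case $\rho$ is irrational. Then $q\rho$ is equidistributed modulo $M$ along every residue class of $q$ modulo $M$. So $(q,l(q))$ is equidistributed modulo every fixed integer $M$.

Let $B>\max|n_i|$. Modulo a prime $\mathfrak p>B$, the polynomial $f$ has at most two roots. Consider the integers $q$ for which no prime $\mathfrak p\in(B,B']$ satisfies both $\mathfrak p\mid q$ and $\mathfrak p\nmid f(l)$. Their density is at most
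\[
\prod_{B<\mathfrak p\le B'}\Big(1-\frac{\mathfrak p-2}{\mathfrak p^2}\Big),
\]
which tends to $0$ as $B'\to\infty$. For all other $q$, we have $|\mathcal K_q|\le q/B$. Letting $B'\to\infty$ and then $B\to\infty$ proves the claim.

\emph{Step 4: Conclusion.} Let $\rho$ be irrational. The conditions $\nt{r\vartheta_1-m\vartheta_2}>\eps_r$, for $|r|\le R$, $|m|\le1$ and $(r,m)\ne(0,0)$, define an open subset of $\T^2$. Its measure is at least $1-6\sum_{r\in\Z}\eps_r$, which is at least $\frac12$ for small $c$. By Step 3, a proportion at least $\eta|J|-o(1)$ of $\mathcal F$ satisfies these conditions together with $\vartheta_0\in J$ and $\nt{\vartheta_3}<\eta$.

Let $\rho=a/b$. Then $l=q\rho$ and $\vartheta_3=0$. Moreover, $\vartheta_2=\bar pa/b$ has order exactly $b\ge2$ in $\T$. Thus \eqref{eq:bad} cannot hold with $r=0$ if $\eps_0<1/b$. For $r\neq0$, it implies $\nt{br\vartheta_1}<b\eps_r$. For $c$ small in terms of $b$, these inequalities with $0<|r|\le R$ exclude a finite union of intervals of $\vartheta_1$, of total measure at most $\frac12$. By Step 3, a proportion at least $\frac12|J|-o(1)$ of $\mathcal F$ lies in $J$ and avoids them. If $\rho=\frac12$, then $h/q=\vartheta_2=\frac12$, and so $s=1$.

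In both cases we have found the fractions required in Step 1. This proves Lemma \ref{lm:count}. \qed

\begin{thebibliography}{HanLemSch2}

\bibitem[Avi]{Avi} Avila, A. {\em Global theory of one-frequency Schr\"odinger operators}, Acta Math.\ 215 (2015), 1--54.

\bibitem[Bou1]{B1} Bourgain, J. {\em Positive Lyapounov exponents for most energies}, in: Geometric aspects of functional analysis, Lecture Notes in Math.\ 1745, Springer, 2000, 37--66.

\bibitem[Bou2]{B2} Bourgain, J. {\em On the spectrum of lattice Schr\"odinger operators with deterministic potential}, J.\ Anal.\ Math.\ 87 (2002), 37--75.

\bibitem[Bou3]{B3} Bourgain, J. {\em Green's function estimates for lattice Schr\"odinger operators and applications}, Annals of Mathematics Studies 158, Princeton University Press, 2005.

\bibitem[BouGolSch]{BGS} Bourgain, J., Goldstein, M., Schlag, W. {\em Anderson localization for Schr\"odinger operators on $\Z$ with potentials given by the skew-shift}, Comm.\ Math.\ Phys.\ 220 (2001), 583--621.

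\bibitem[CelSel]{CS} Cellarosi, F., Selk, Z. {\em Stochastic calculus for the theta process}, arXiv:2406.05523.

\bibitem[DamEmiFil]{DEF} Damanik, D., Emilsd\'ottir, \'I., Fillman, J. {\em The Schwartzman group of an affine transformation}, arXiv:2303.03308.

\bibitem[DamFil]{DF} Damanik, D., Fillman, J. {\em Gap labelling for discrete one-dimensional ergodic Schr\"odinger operators}, arXiv:2203.03696.

\bibitem[Dav]{Dav} Davie, A.M. {\em Differential equations driven by rough paths: an approach via discrete approximation}, Appl.\ Math.\ Res.\ Express (2008), abm009.

\bibitem[FieJurK\"or]{FJK} Fiedler, H., Jurkat, W., K\"orner, O. {\em Asymptotic expansions of finite theta series}, Acta Arith.\ 32 (1977), 129--146.

\bibitem[FigPas]{FP} Figotin, A., Pastur, L. {\em Spectra of random and almost-periodic operators}, Springer, 1992.

\bibitem[Fur]{Fur} Furman, A. {\em On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann.\ Inst.\ H.\ Poincar\'e Probab.\ Statist.\ 33 (1997), 797--815.

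\bibitem[HanLemSch1]{HLS1} Han, R., Lemm, M., Schlag, W. {\em Effective multi-scale approach to the Schr\"odinger cocycle over a skew shift base}, arXiv:1803.02034.

\bibitem[HanLemSch2]{HLS2} Han, R., Lemm, M., Schlag, W. {\em Weyl sums and the Lyapunov exponent for the skew-shift Schr\"odinger cocycle}, arXiv:1807.00233.

\bibitem[HarLit]{HL} Hardy, G.H., Littlewood, J.E. {\em Some problems of diophantine approximation}, Acta Math.\ 37 (1914), 193--239.

\bibitem[Her]{Her} Herman, M.-R. {\em Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnol'd et de Moser sur le tore de dimension 2}, Comment.\ Math.\ Helv.\ 58 (1983), 453--502.

\bibitem[IwaKow]{IK} Iwaniec, H., Kowalski, E. {\em Analytic number theory}, AMS Colloquium Publications 53, 2004.

\bibitem[KieLem]{KL} Kielstra, P.M., Lemm, M. {\em On the finite-size Lyapunov exponent for the Schr\"odinger operator with skew-shift potential}, arXiv:1904.08871.

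\bibitem[Kru1]{K1} Kr\"uger, H. {\em Multiscale analysis for ergodic Schr\"odinger operators and positivity of Lyapunov exponents}, J.\ Anal.\ Math.\ 115 (2011), 343--387.

\bibitem[Kru2]{K2} Kr\"uger, H. {\em An explicit skew-shift Schr\"odinger operator with positive Lyapunov exponent at small coupling}, arXiv:1206.1362.

\bibitem[Lyo]{Lyo} Lyons, T. {\em Differential equations driven by rough signals}, Rev.\ Mat.\ Iberoamericana 14 (1998), 215--310.

\bibitem[ShiWen]{SW} Shi, Y., Wen, L. {\em All coupling Anderson localization in the quantum kicked rotor model}, arXiv:2611.18320.

\bibitem[SorSpe]{SS} Sorets, E., Spencer, T. {\em Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials}, Comm.\ Math.\ Phys.\ 142 (1991), 543--566.

\bibitem[Tit]{Tit} Titchmarsh, E.C. {\em The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.

\end{thebibliography}
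\end{document}
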